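\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tf}{\tilde f}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Example}{Example}[section]

\begin{document}
\title[Periodic Cauchy problems and smooth isometric embeddings]{Periodic Cauchy problems and smooth isometric\\[1mm] embeddings near the Janet dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
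\subjclass[2020]{Primary 53C42, 53B25; Secondary 35A10, 58C15}
\keywords{Isometric embeddings, Nash embedding theorem, Janet dimension, Cauchy problem, constraint equations, corrugations}

\begin{abstract}
An analytic Riemannian manifold of dimension $n$ has local isometric embeddings into the Euclidean space of dimension $n(n+1)/2$. We prove that one additional dimension suffices for every smooth metric, which answers a question of Gromov. We also prove that every compact smooth Riemannian $n$-manifold has a smooth isometric embedding in dimension $(n+1)(n+2)/2$. For all $n\ge 3$ this improves the bounds of Gromov and G\"unther in the Nash embedding theorem. The proofs split the embedding equation into evolution equations in a fast periodic time and constraint equations for the amplitudes of the oscillations.
\end{abstract}

\maketitle

\section{Background and main results}

By Nash's theorem \cite{Nash56}, every smooth Riemannian manifold $(M,g)$ is isometric to a smooth submanifold of some $\R^q$. Here and below, smooth means $C^\infty$. A basic problem is to determine how small $q$ can be. If $\dim M=n$, an isometric immersion is a solution of
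\begin{equation}\label{iso}
G(f):=df\cdot df=g,
\end{equation}
a system of $s_n:=n(n+1)/2$ equations. For analytic metrics, Janet, Cartan and Burstin \cite{Janet,Cartan,Burstin} solved \eqref{iso} locally with $q=s_n$, using the Cauchy-Kowalevski Theorem. For $q<s_n$ a generic metric admits no smooth local solution \cite{GR}. For smooth metrics there are thus two questions:
\begin{enumerate}[(A)]
\item {\em Local problem:} How many dimensions beyond $s_n$ are needed to embed a neighbourhood of a point?
\item {\em Global problem:} How many are needed to embed a compact manifold?
\end{enumerate}

For (A), Greene \cite{Greene} and Gromov and Rokhlin \cite{GR} showed that $n$ additional dimensions suffice. We know of no result for arbitrary $n$ and $g$ that gains more than one dimension on this. Poznyak \cite{Poznyak} embedded surfaces locally in $\R^4$. Results for $q=s_n$ are available in low dimensions under curvature assumptions, see \cite{BGY,HanHong}. Gromov has asked whether one additional dimension is always enough, see the discussion in \cite{Gromov17}. We show that it is.

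\begin{mthm}\label{local}
Every point of a smooth Riemannian manifold of dimension $n$ has a neighbourhood with a smooth isometric embedding into $\R^{s_n+1}$.
\end{mthm}

Let $\II$ be the vector valued second fundamental form of an immersion $f$. We call a covector $\xi\ne0$ {\em non-characteristic} if $\II$ is injective on $S^2(\ker\xi)$, and we call $f$ {\em admissible} if there is such a covector at every point. This is Janet's condition. It can be met for $q\ge s_n$, whereas the free maps in Nash's perturbation theorem need $q\ge s_n+n$. Theorem~\ref{local} is a consequence of the following perturbation theorem.

\begin{mthm}\label{stable}
Let $M$ be a compact $n$-manifold, possibly with boundary, and let $f:M\to\R^q$ be a smooth admissible immersion with $q\ge s_n+1$. Then every smooth metric in a $C^\infty$-neighbourhood of $G(f)$ is induced by a smooth immersion into $\R^q$. If the neighbourhood is small enough, this immersion is as $C^3$-close to $f$ as we wish.
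\end{mthm}

For (B), Nash's dimension $n(3n+11)/2$ was lowered to $s_n+2n+3$ by Gromov \cite{Gromov86}. The best general bound known to us is G\"unther's $s_n+\max\{2n,n+5\}$ from \cite{Guenther}. We replace it by $s_n+n+1$. Recall that $f$ is {\em strictly short} if $g-G(f)$ is positive definite.

\begin{mthm}\label{global}
Every compact smooth Riemannian manifold $(M,g)$ of dimension $n$ has a smooth isometric embedding into $\R^q$ for $q\ge (n+1)(n+2)/2$. If $M$ is closed, every smooth strictly short map $M\to\R^q$ is a uniform limit of such embeddings.
\end{mthm}

For surfaces, Gromov's bound $q=5$ in \cite{Gromov86} is better by one.

Our approach resembles the way in which Baum, Leistner and Lischewski \cite{BLL} construct Lorentzian metrics with a parallel null vector field. They replace the equation by differentiated consequences of it that form an evolution system. The defect in the original equation then propagates, and only constraint equations remain to be satisfied. For \eqref{iso} such a reduction goes back to Janet, and in both settings the evolution system is solved for analytic data.

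We remove the need for analyticity by taking as time a {\em fast periodic variable} $\theta=t/\ep$. In Section~\ref{sec-evol} the evolution equations are solved to every order in $\ep$ by integrating trigonometric polynomials, and the defect turns out to be independent of $\theta$. The constraint is therefore an equation for a mean value. For $q>s_n$ there are periodic solutions with freely prescribed amplitude, and in Section~\ref{sec-constr} we use these amplitudes to solve the constraint. An arbitrarily small power of the error then pays for each increase in frequency, and the resulting iteration converges in $C^\infty$. Sections~\ref{sec-prim} and~\ref{sec-ex} contain the global construction.

Several other ingredients are borrowed. Adding oscillations to a short map is Nash's method \cite{Nash54}, which was combined with mollification in \cite{CDS}. The iteration for the amplitudes is due to K\"all\'en \cite{Kallen}. The repeated removal of oscillating errors is close to the iterated integration by parts of Cao, Hirsch and Inauen \cite{CHI}. Related schemes give $C^{1,\alpha}$ solutions in the codimension of Theorem~\ref{local}, for surfaces \cite{IL} and for the Monge-Amp\`ere system \cite{CHIL}. Finally, Gromov and G\"unther also add one primitive metric at a time by a formal twist followed by a perturbation, working with free maps throughout.

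Our method gives nothing for $q=s_n$, and it leaves the following questions unanswered:
\begin{itemize}
\item Does Theorem~\ref{global} hold in dimension $s_n+C$ with $C$ independent of $n$? We need a number of additional dimensions that grows with $n$ only for general position arguments in Section~\ref{sec-ex}.
\item Does Theorem~\ref{global} hold for non-compact manifolds, and in the analytic category?
\end{itemize}

\section{Immersions with non-characteristic covectors}\label{sec-prelim}

From now on $M$ is a compact manifold of dimension $n\ge2$, possibly with boundary, and
\[ q=s_n+m,\qquad m\ge1.\]
Lengths refer to a fixed background metric. All maps are smooth. They may depend on a parameter $p$ in a compact cube $\cP$; this will be needed for Lemma~\ref{transv}. We write $\|\cdot\|_s$ for the $C^s$-norm on $M\times\cP$, while $d$ and jets refer to $M$ only. We use Nash's smoothing operators $J_\tau$, $\tau\ge1$, obtained by extension and convolution. They satisfy
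\begin{equation}\label{smoothing}
\|J_\tau u\|_{s}\le C_{s}\tau^{s-r}\|u\|_r,\qquad
\|u-J_\tau u\|_r\le C_{s}\tau^{r-s}\|u\|_s\qquad(r\le s).
\end{equation}
Products of one-forms are symmetrised, so that
\[G(f+v)=G(f)+L_fv+G(v),\qquad L_fv:=2\,df\cdot dv.\]

Let $f$ be an immersion and $\xi\neq 0$ a covector. We write $Z=Z^\top+Z^\perp$ for the tangential and normal parts of $Z\in\R^q$, and we set
\begin{gather*}
\cN(\xi):=\{w\text{ normal}\mid w\cdot\II\text{ vanishes on }\ker\xi\},\\
B_\xi:\R^q\to S^2T_x^*M,\qquad B_\xi Z:=2\,\xi\,(Z\cdot df)-2\,Z\cdot\II .
\end{gather*}

\begin{Lemma}\label{symbol}
The covector $\xi$ is non-characteristic if and only if $B_\xi$ is onto. In this case $\dim\cN(\xi)=m$, and every $w\in\cN(\xi)$ is the normal part of a unique element of $\ker B_\xi$. If $f$ is admissible, the non-characteristic covectors are open and dense in every $T_x^*M$.
\end{Lemma}
\begin{proof}
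The map $B_\xi$ takes the tangent space isomorphically onto the space of forms $\xi\eta$. This is the kernel of the restriction to $\ker\xi$. The induced map from the normal space to $S^2(\ker\xi)^*$ is a multiple of the transpose of $\II|_{S^2(\ker\xi)}$. As $q-n-s_{n-1}=m$, the first two statements follow. The last one holds because $B_\xi$ is polynomial in $\xi$.
\end{proof}

Let $\Xi\subset T^*M\setminus0$ be compact. We say that $f$ is {\em $\Lambda$-controlled on $\Xi$} if
\[\|f\|_2\le\Lambda,\qquad |df(X)|\ge|X|/\Lambda,\qquad |\II(\sigma)|\ge|\sigma|/\Lambda\]
for all $X\in TM$, $\xi\in\Xi$ and $\sigma\in S^2(\ker\xi)$. By the {\em algebraic data} of $f$ at $\xi$ we mean $df$, $\II$, the projections onto the tangent space and onto $\cN(\xi)$, the right inverse $B_\xi^+=B_\xi^*(B_\xi B_\xi^*)^{-1}$, and the lift $\cN(\xi)\to\ker B_\xi$. They are rational functions of the $2$-jet of $f$, with degrees bounded in terms of $n$ and $q$. If $f$ is $\Lambda$-controlled, their denominators are bounded below by a fixed negative power of $\Lambda$. Hence there is an integer $c=c(n,q)\ge 4$ with the following properties for large $\Lambda$:
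\begin{enumerate}
\item[(C1)] If $f$ is $\Lambda$-controlled and $\|\tf-f\|_2\le\Lambda^{-c}$, then $\tf$ is $2\Lambda$-controlled.
\item[(C2)] Let $f$ be $\Lambda$-controlled with $\|f\|_{s+2}\le C_s\Lambda\tau^s$ for all $s$, and let $\xi$ be a fixed one-form. At the points where $\xi\in\Xi$, the derivatives of order $s$ of the algebraic data are bounded by $C'_s\Lambda^{c(s+1)}\tau^s$.
\end{enumerate}

A {\em system of phases} is a finite family of functions $\psi_j,\chi_j$ on $M$, $1\le j\le I$, such that the forms $\chi_j^2d\psi_j^2$ span $S^2T^*M$ at every point. Its {\em metric} is
\[\gamma:=\sum_j\chi_j^2\,d\psi_j^2 .\]
We fix smooth fibrewise linear functions $\ell_j$ on $S^2T^*M$ with
\begin{equation}\label{ell}
\sum_j\chi_j^2\,\ell_j(h)\,d\psi_j^2=h\qquad\text{for all }h.
\end{equation}
For $k\in\Z^I$ put $|k|=\max|k_j|$, $k\cdot\psi=\sum k_j\psi_j$ and $S_k=\bigcap_{k_j\ne0}\supp\chi_j$, with $S_0=M$. For an integer $H$ let
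\[\Xi_H:=\{d_x(k\cdot\psi)\mid 0<|k|\le H,\ x\in S_k\}.\]

\begin{Lemma}\label{phases}
Let $\Gamma\subset T^*M\setminus0$ be open, invariant under multiplication by non-zero real numbers, and non-empty over every point. For every $H$ there is a system of phases with $\Xi_H\subset\Gamma$. If $\Gamma$ is dense in every fibre, the metric $\gamma$ can be prescribed.
\end{Lemma}
\begin{proof}
At each point choose $s_n$ covectors in $\Gamma$ whose squares form a basis, and extend them to differentials of functions. They keep both properties near the point. A finite partition of unity $\sum\rho_\lambda^2=1$ then gives a system of phases with $d\psi_j\in\Gamma$ on $\supp\chi_j$.

Every positive definite form is a combination, with positive coefficients, of a basis of squares, and this is an open condition on the covectors. So in the dense case we can arrange that the given metric equals $\sum c_j\,d\psi_j^2$ with $c_j>0$ on each neighbourhood. We then use the cut-off functions $\rho_\lambda\sqrt{c_j}$.

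Finally replace $(\psi_j,\chi_j)$ by $(T^j\psi_j,T^{-j}\chi_j)$, which does not change $\gamma$. If $j$ is the largest index with $k_j\ne0$, then $T^{-j}\sum_ik_iT^id\psi_i=k_jd\psi_j+O(H/T)$. For large $T$ this lies in $\Gamma$ on $S_k$.
\end{proof}

\section{Constraint and evolution equations in a fast time}\label{sec-evol}

Let $\overline U$ be a closed coordinate ball in the interior of $M$, with coordinates $(y^1,\dots,y^{n-1},t)$. The lower indices $a,b$ and $t$ denote derivatives in $y^a,y^b$ and $t$. Assume that $dt$ is non-characteristic for $f$ on $\overline U$. This means that the $s_n$ vectors
\begin{equation}\label{basis}
f_a,\quad f_t,\quad f_{ab}\quad(a\le b)
\end{equation}
are linearly independent. Their orthogonal complement is $\cN(dt)$, for which we fix an orthonormal frame $\nu_1,\dots,\nu_m$. For maps $C^2$-close to $f$ we use the frame obtained from this one by projection and orthonormalisation.

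We look for maps of the form
\[F(x)=f(x)+\ep\,u(x,t/\ep),\]
where $u(x,\theta)$ is $2\pi$-periodic in $\theta$. A dot denotes $\partial_\theta$. Treating $x$ and $\theta$ as independent variables, the tensor $E=G(F)-G(f)$ has the components
\begin{equation}\label{E}
\begin{aligned}
E_{ab}&=\ep\,(f_a\cdot u_b+f_b\cdot u_a)+\ep^2u_a\cdot u_b,\\
E_{ta}&=f_a\cdot\dot u+\ep\,(f_a\cdot u_t+f_t\cdot u_a+\dot u\cdot u_a)+\ep^2u_t\cdot u_a,\\
E_{tt}&=2f_t\cdot\dot u+|\dot u|^2+2\ep\,(f_t+\dot u)\cdot u_t+\ep^2|u_t|^2 .
\end{aligned}
\end{equation}
The component $w_0+\ep w_1$ of $\dot u$ in $\cN(dt)$ will be prescribed. We need two types of such data, given by functions $\varrho,\chi\in C_c^\infty(U)$:
\begin{align*}
\text{type I:}&\quad w_0=\varrho\,(\cos\theta\,\nu_1+\sin\theta\,\nu_2),\quad w_1=0\qquad(m\ge2),\\
\text{type II:}&\quad w_0=0,\quad w_1=\chi\sum_{\kappa=1}^m(p_\kappa\sin\theta-p_{m+\kappa}\cos\theta)\,\nu_\kappa\qquad(p\in\cP\subset\R^{2m}).
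\end{align*}
For type II we set $\varrho=0$. We denote by $S$ the support of $\varrho$ for type I and that of $\chi$ for type II.

\begin{Proposition}\label{formal}
There is a formal series $u=\sum_{j\ge0}\ep^ju^{(j)}$ of trigonometric polynomials in $\theta$ with mean zero such that
\[E=\varrho^2dt^2+\sum_{j\ge1}\ep^je^{(j)},\]
with $e^{(j)}$ independent of $\theta$. We have $\dot u^{(0)}=w_0$, and for type II also $\dot u^{(1)}=w_1$. The coefficients $u^{(j)}=u^{(j)}[f]$ and $e^{(j)}=e^{(j)}[f]$ vanish outside $S$ and depend smoothly on $p$ and on a finite jet of $f$.
\end{Proposition}
\begin{proof}
Let ${}^\circ$ denote subtraction of the mean in $\theta$. We impose the evolution equations
\begin{equation}\label{evol}
E_{ta}^\circ=0,\qquad E_{tt}^\circ=0,\qquad
\partial_aE_{tb}^\circ+\partial_bE_{ta}^\circ-\ep^{-1}\dot E_{ab}=0.
\end{equation}
They imply $\dot E=0$. By \eqref{E} they have the form
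\[f_a\cdot\dot u=\ep\Phi^1_a,\qquad 2f_t\cdot\dot u+(|\dot u|^2)^\circ=\ep\Phi^2,\qquad 2f_{ab}\cdot\dot u=\ep\Phi^3_{ab}.\]
Each $\Phi$ is the mean-free part of a polynomial in $\ep$ and in the derivatives of $f$ and $u$, and it vanishes for $u=0$.

Since $|w_0|^2=\varrho^2$ does not depend on $\theta$, the choice $\dot u^{(0)}=w_0$ solves these equations at order zero, where it gives $E=\varrho^2dt^2$. At order $j\ge1$ the unknown $\dot u^{(j)}$ enters $|\dot u|^2$ only through $2w_0\cdot\dot u^{(j)}$. This term is known, because the component of $\dot u^{(j)}$ in $\cN(dt)$ is prescribed. So the equations give the scalar products of $\dot u^{(j)}$ with the vectors \eqref{basis}, as trigonometric polynomials of mean zero that are determined by the earlier coefficients. This determines $\dot u^{(j)}$, and integration in $\theta$ gives $u^{(j)}$. The remaining statements follow from the recursion.
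\end{proof}

\begin{Remark}
The recursion loses derivatives at each order, but we shall use only finitely many orders at a time. It does not remove the tensors $e^{(j)}$. To compensate for them is the constraint of the problem.
\end{Remark}

Next we solve the linearised evolution equations for several fast times at once, with estimates. Fix a system of phases and an integer $H$, and let $\mu$ be a large parameter. An {\em oscillating field} is a finite sum
\[u=\sum_{k\in\Z^I}u_k\,e^{i\mu k\cdot\psi},\qquad u_{-k}=\overline{u_k},\qquad\supp u_k\subset S_k,\]
which we identify with the family of its coefficients. Its {\em degree} is the largest $|k|$ that occurs, and its {\em mean} is $\langle u\rangle:=u_0$. We call $u$ {\em slow} if $u=u_0$. Products and derivatives of oscillating fields are oscillating fields, since $S_k\cap S_{k'}\subset S_{k+k'}$. We write
\[u=\cO(\alpha)\qquad\text{if}\qquad\|u_k\|_s\le C_s\,\alpha\,\mu^{0.91s}\quad\text{for all $k$ and $s$},\]
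and we use the same notation for single coefficients. These bounds multiply under products. Moreover $u=\cO(\alpha)$ implies $du=\cO(\mu\alpha)$ and $\|u\|_s\le C_s\alpha\mu^s$.

We consider immersions with
\begin{equation}\label{hyp}
\begin{gathered}
f\text{ is $\Lambda$-controlled on }\Xi_H\subset T^*M\setminus 0,\qquad\Lambda^c\le\mu^{0.001},\\
\|f\|_{s+2}\le C_s\Lambda\mu^{0.9s}\quad\text{for all }s.
\end{gathered}
\end{equation}
In Lemma~\ref{waves} and Proposition~\ref{stage}, all constants and all lower bounds on $\mu$ depend only on the system of phases, the fixed integers and the constants in the hypotheses.

\begin{Lemma}\label{waves}
Assume \eqref{hyp} and fix an integer $r$.
\begin{enumerate}
\item There is a linear operator $R$ which takes oscillating symmetric tensors $z$ of mean zero and degree at most $H$ to oscillating $\R^q$-valued fields, and which does not raise the degree. If $z=\cO(\alpha)$, then
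\[Rz=\cO(\mu^{0.002}\alpha),\qquad L_fRz-z=\cO(\mu^{-r}\alpha).\]
\item Let $\phi=k\cdot\psi$ with $0<|k|\le H$, and let $w=\cO(\alpha)$ be a slow section of $\cN(d\phi)$ supported in $S_k$. Then there is a complex coefficient $V$, linear in $w$ and supported in $S_k$, with
\[V-w=\cO(\mu^{-0.08}\alpha),\qquad L_f(Ve^{i\mu\phi})=\cO(\mu^{-r}\alpha).\]
\end{enumerate}
\end{Lemma}
\begin{proof}
By (C2) the algebraic data at $d\phi$ are $\cO(\mu^{0.001})$ on $S_k$. For $Z:M\to\mathbb C^q$ put $\iota Z=Z^\perp+(i\mu)^{-1}Z^\top$ and $PZ=(i\mu)^{-1}L_f(Z^\top)$. From $df\cdot dZ^\perp=-Z\cdot\II$ we obtain
\[L_f\big(\iota Z\,e^{i\mu\phi}\big)=(B_{d\phi}Z+PZ)\,e^{i\mu\phi}.\]
On coefficients supported in $S_k$, the first order operator $T=PB^+_{d\phi}$ takes $\cO(\alpha)$ to $\cO(\mu^{-0.087}\alpha)$. Define
\[R_k:=\iota\, B^+_{d\phi}\sum_{j=0}^{20r-1}(-T)^j .\]
Then $L_f(R_kz_k\,e^{i\mu\phi})=(z_k-T^{20r}z_k)\,e^{i\mu\phi}$. We use $R_k$ for one index of each pair $\pm k$ and its complex conjugate for the other. This proves (1).

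For (2), let $Z\in\ker B_{d\phi}$ be the lift of $w$ from Lemma~\ref{symbol}, and put $V=\iota Z-R_kPZ$. The estimates follow from $PZ=\cO(\mu^{-0.087}\alpha)$.
\end{proof}

\section{Solving the constraint equations for smooth data}\label{sec-constr}

We first solve the constraint approximately. The operator $\cE$ in the next statement will be zero in this section. In Section~\ref{sec-prim} it will account for the tensors $e^{(j)}$.

\begin{Proposition}\label{stage}
Fix integers $N,D\ge2$, $l\ge0$ and $A\ge\max\{20,4l\}$, and put $H=qD^{4N}$ and $\delta=\mu^{-A}$. Let $f$ satisfy \eqref{hyp}, and let $h=\cO(\delta/\mu)$ be a slow symmetric tensor. Let $\cE(v)$ be a polynomial of degree at most $D$ in the $l$-jet of $v$, with values in symmetric tensors and with slow coefficients that are $\cO(\delta^2)$. Then for large $\mu$ there is an oscillating field $v=\cO(\delta^{1/2})$ with
\[G(f+v)+\cE(v)=G(f)+\delta\gamma+h+\cO(\delta^N).\]
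\end{Proposition}
\begin{proof}
Put $Q(v)=G(v)+\cE(v)$. We have to solve $L_fv+Q(v)=\delta\gamma+h$ up to $\cO(\delta^N)$. We use Lemma~\ref{waves} with $r=AN$.

Let $\beta=(\beta_1,\dots,\beta_I)=\cO(1)$ be slow real functions, to be chosen later. Let $\Pi_j$ be the orthogonal projection onto $\cN(d\psi_j)$, and let $e_1,\dots,e_q$ be the standard basis of $\R^q$. Lemma~\ref{waves}(2), applied to $\phi=\kappa\psi_j$ and $w=\delta^{1/2}\chi_j\beta_j\Pi_je_\kappa$, gives coefficients $V_{j\kappa}$. Set
\[W=\sqrt{\frac2m}\ \sum_{j=1}^I\sum_{\kappa=1}^q\frac1{\kappa\mu}\operatorname{Re}\big(V_{j\kappa}e^{i\kappa\mu\psi_j}\big).\]
This field is linear in $\beta$, has degree at most $q$, and satisfies
\[W=\cO(\delta^{1/2}\mu^{-0.99}),\qquad L_fW=\cO(\delta^N).\]
Different summands have different indices $\pm k$, so their products do not contribute to the mean of $G(W)$. Since $\sum_\kappa|\Pi_je_\kappa|^2=m$, we get
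\begin{equation}\label{meanW}
\langle G(W)\rangle=\delta\sum_j\chi_j^2\beta_j^2\,d\psi_j^2+\cO(\delta\mu^{-0.07}).
\end{equation}

Now we remove the oscillating part of $Q$. Define
\[v_0=W,\qquad v_{i+1}=W-R\big(Q(v_i)-\langle Q(v_i)\rangle\big),\qquad 0\le i<4N.\]
The degree of $v_i$ is at most $qD^i$, so $R$ is defined at each step. Induction gives $Q(v_i)=\cO(\delta\mu^{0.02})$ and $v_i-W=\cO(\delta\mu^{0.03})$. If two such fields differ by $\cO(\alpha)$, then their values under $Q$ differ by
\[\cO\big((\delta^{1/2}\mu^{1.01}+\delta^2\mu^l)\alpha\big)=\cO(\delta^{1/3}\alpha).\]
Here we used that their $l$-jets are $\cO(\delta^{1/4})$. Hence $v_{i+1}-v_i=\cO(\delta^{1+i/4}\mu^{0.03})$, and $v(\beta):=v_{4N}$ satisfies
\begin{equation}\label{oscsolved}
L_fv(\beta)+Q(v(\beta))=\langle Q(v(\beta))\rangle+\cO(\delta^N).
\end{equation}

It remains to solve the constraint $\langle Q(v(\beta))\rangle=\delta\gamma+h$. Write
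\[\langle Q(v(\beta))\rangle=\delta\Big(\sum_j\chi_j^2\beta_j^2\,d\psi_j^2+\Theta(\beta)\Big).\]
Then $\Theta$ is a finite sum of multilinear differential expressions in $\beta$. The terms coming from the error in \eqref{meanW} are $\cO(\mu^{-0.07})$. Every other term contains a factor from $v(\beta)-W$ or a coefficient of $\cE$, and is $\cO(\delta^{1/4})$. These estimates hold term by term, also when the arguments of a multilinear term are different functions of size $\cO(1)$. So for $\beta,\beta'=\cO(1)$ with $\beta-\beta'=\cO(\alpha)$ we have
\[\Theta(\beta)=\cO(\mu^{-1/20}),\qquad\Theta(\beta)-\Theta(\beta')=\cO(\mu^{-1/20}\alpha).\]
With $\ell_j$ from \eqref{ell}, define
\[\beta_j^{0}=1,\qquad\beta_j^{i+1}=\sqrt{1+\ell_j\big(h/\delta-\Theta(\beta^i)\big)},\qquad0\le i\le20AN.\]
For large $\mu$ the finitely many radicands lie between $1/2$ and $2$. The chain rule gives $\beta^i=\cO(1)$ and $\beta^{i+1}-\beta^i=\cO(\mu^{-(i+1)/20})$. By \eqref{ell},
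\[\langle Q(v(\beta^{i+1}))\rangle=\delta\gamma+h+\delta\big(\Theta(\beta^{i+1})-\Theta(\beta^i)\big).\]
For $i=20AN$ the last term is $\cO(\delta^N)$. Together with \eqref{oscsolved} this proves the claim.
\end{proof}

The integer $H$ does not depend on $A$. We can therefore keep one system of phases and let $A$ tend to infinity during an iteration. This is what makes the limit smooth.

\begin{Theorem}\label{exact}
There is an integer $K=K(n,q)\ge1$ with the following property. Fix a system of phases with metric $\gamma$ and with $\Xi:=\Xi_{256q}\subset T^*M\setminus0$. For $\ep$ in a sequence tending to zero, let $F_\ep$ be immersions that are $\ep^{-2}$-controlled on $\Xi$, and let $g_\ep$ be metrics with
\begin{gather*}
\|F_\ep\|_s+\|g_\ep\|_s\le C_s\ep^{-s}\quad\text{for all }s,\\
\|g_\ep-G(F_\ep)-\ep^K\gamma\|_0\le C\ep^{2K}.
\end{gather*}
Then for small $\ep$ there is a smooth admissible immersion $f_\ep$ with $G(f_\ep)=g_\ep$ and $\|f_\ep-F_\ep\|_3\le\ep$.
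\end{Theorem}
\begin{proof}
We omit the index $\ep$. Put
\[K=60000\,c,\qquad\Lambda=\ep^{-2},\qquad\mu_0=\ep^{-3000c},\qquad\mu_{i+1}=\mu_i^{6/5}.\]
Starting from $A_0=20$ and $f_0=F$, we construct integers $A_{i+1}\in\{A_i,A_i+1\}$ and maps $f_i$ such that, with $\delta_i=\mu_i^{-A_i}$,
\begin{align}
\|g-G(f_i)-\delta_i\gamma\|_0&\le\delta_i/\mu_i,\label{ind1}\\
\|f_i\|_s+\|g\|_s&\le\mu_i^{0.85s}\quad\text{for }s=100A_i,\label{ind2}\\
\|f_i-F\|_3&\le\textstyle\sum_{j<i}\mu_j^{-1}.\label{ind3}
\end{align}
Since $\delta_0=\ep^K$, these hold for $i=0$ if $\ep$ is small.

Assume that they hold for $i$, and write $\mu,A,\delta$ for $\mu_i,A_i,\delta_i$. We claim that the next step is possible, for either choice of $A_{i+1}$, as soon as $\mu\ge\mu_*(A)$. Here $\mu_*(A)$ and all constants below depend on $A$, but not on $i$ or $\ep$.

Put $\tau=\mu^{0.9}$, $\tf=J_\tau f_i$ and $E=g-G(f_i)-\delta\gamma$. For $s=100A$, the product estimate $\|G(f_i)\|_{s-1}\le C\|f_i\|_1\|f_i\|_s$ gives $\|E\|_{s-1}\le C\Lambda\mu^{0.85s}$. So \eqref{smoothing} and \eqref{ind2} imply
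\begin{equation}\label{smerr}
\|\tf-f_i\|_r\le C\mu^{r-5A}\quad(r\le A),\qquad\|E-J_\tau E\|_0\le C\Lambda\mu^{1-5A}.
\end{equation}
In particular $\|\tf-F\|_2\le3/\mu_0\le\Lambda^{-c}$. By (C1) and \eqref{smoothing}, the map $\tf$ satisfies \eqref{hyp} with $2\Lambda$ in place of $\Lambda$. By \eqref{ind1} and \eqref{smoothing},
\[h:=J_\tau E-\delta_{i+1}\gamma=\cO(\delta/\mu).\]
Apply Proposition~\ref{stage} to $\tf$ and $h$, with $N=D=2$ and $\cE=0$, and put $f_{i+1}=\tf+v$. Using \eqref{smerr} we obtain
\begin{align*}
\|g-G(f_{i+1})-\delta_{i+1}\gamma\|_0&\le C\mu^{-2A},\\
\|f_{i+1}\|_s+\|g\|_s&\le C_s\mu^s\qquad(s\ge2),\\
\|f_{i+1}-f_i\|_r&\le C\mu^{r-A/2}\qquad(r\le A).
\end{align*}
We have $\delta_{i+1}/\mu_{i+1}\ge\mu^{-1.2(A+2)}$ with $1.2(A+2)<2A$, and $\mu_{i+1}^{0.85}=\mu^{1.02}$. So for $\mu\ge\mu_*(A)$ the estimates \eqref{ind1} and \eqref{ind2} hold for $i+1$, and
\begin{equation}\label{incr}
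\|f_{i+1}-f_i\|_r\le\mu_i^{-1}\qquad\text{for }r\le A_i/4 .
\end{equation}
This includes \eqref{ind3} for $i+1$, and the claim is proved.

Now take $\ep$ so small that $\mu_0\ge\mu_*(20)$. Choose $A_{i+1}=A_i+1$ if $\mu_{i+1}\ge\mu_*(A_i+1)$, and $A_{i+1}=A_i$ otherwise. Then $\mu_i\ge\mu_*(A_i)$ for all $i$, and $A_i\to\infty$ because $\mu_i\to\infty$. By \eqref{incr} the maps $f_i$ converge in every $C^r$. The limit induces $g$ by \eqref{ind1}, and its $C^3$-distance from $F$ is at most $2/\mu_0\le\ep$. It is admissible by (C1), since $\Xi$ meets every fibre of $T^*M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
The $C^\infty$-topology is metrisable, so it suffices to treat the tail of a sequence of metrics $g_i\to G(f)$. By Lemmas~\ref{symbol} and~\ref{phases} there is a system of phases with $\gamma=G(f)$ such that $\Xi_{256q}$ consists of non-characteristic covectors of $f$. Choose $\ep_i\to0$ with $\|g_i-G(f)\|_0\le\ep_i^{2K}$. Then Theorem~\ref{exact} applies to the maps $(1-\ep_i^K)^{1/2}f$ and the metrics $g_i$.
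\end{proof}

\section{Exact solutions for primitive metrics}\label{sec-prim}

We now turn the formal series of Proposition~\ref{formal} into exact solutions. The function $\varrho$ is not assumed to be small.

\begin{Theorem}\label{twist}
Let $M$ be closed, and let $f$ be an admissible embedding for which $dt$ is non-characteristic on the coordinate ball $\overline U$. Let data of type I or II be given. Then for small $\ep$ there are admissible embeddings $f_\ep$, converging uniformly to $f$, with
\[G(f_\ep)=G(f)+\varrho^2dt^2 .\]
For type II they depend smoothly on $p$, and their $2$-jets satisfy
\begin{equation}\label{jets}
j^2f_\ep=j^2f+dt^2\otimes\dot w_1(\,\cdot\,,t/\ep)+o(1).
\end{equation}
Here the middle term changes only the second derivatives, and the remainder tends to zero uniformly together with its first derivatives in $p$.
\end{Theorem}
\begin{proof}
Let $K$ be as in Theorem~\ref{exact}. Choose $l$ such that $u^{(j)}$ and $e^{(j)}$, for $j\le2K$, depend only on $l$-jets. We shall construct maps $\tf=\tf_\ep$ with
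\begin{equation}\label{tfbounds}
\|\tf-f\|_{l+3}\to0,\qquad\|\tf\|_{l+s}\le C_s\ep^{-s}\quad\text{for all }s,
\end{equation}
and then apply Theorem~\ref{exact} to
\[F=F_\ep:=\tf+\sum_{j=0}^{2K}\ep^{j+1}u^{(j)}[\tf](\,\cdot\,,t/\ep).\]
By \eqref{tfbounds} we have $u^{(j)}[\tf]\to u^{(j)}[f]$ in $C^3$ as functions of $(x,p,\theta)$. Moreover $\|F\|_s\le C_s\ep^{-s}$ and $\|F\|_2\le C/\ep$. Proposition~\ref{formal} and \eqref{E} give, in $C^0$,
\begin{equation}\label{GF}
G(F)=G(\tf)+\varrho^2dt^2+\sum_{j=1}^{2K}\ep^je^{(j)}[\tf]+O(\ep^{2K}).
\end{equation}

First we find covectors that are non-characteristic for $F$, uniformly in $\ep$. On $U$ we have
\begin{gather*}
F_a=f_a+o(1),\qquad F_t=f_t+\tilde w_0+o(1),\qquad F_{ab}=f_{ab}+o(1),\\
F_{at}=O(1),\qquad F_{tt}=\ep^{-1}\partial_\theta\tilde w_0+O(1),
\end{gather*}
where $\tilde w_0$ is formed with the frame of $\tf$. For small $\ep$, the bounds $O(1)$ depend only on $f$ and on the given data. Let $\pi$ be the orthogonal projection onto the span of the vectors \eqref{basis} for $\tf$. It annihilates $\tilde w_0$ and $\partial_\theta\tilde w_0$. The kernel of $\xi=dt-\sum\lambda_ady^a$ is spanned by the vectors $\partial_a+\lambda_a\partial_t$. The images under $\pi$ of
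\[F_a,\qquad F_t,\qquad F_{ab}+\lambda_aF_{bt}+\lambda_bF_{at}+\lambda_a\lambda_bF_{tt}\]
differ from the vectors \eqref{basis} by $O(|\lambda|)+o(1)$. So they are uniformly linearly independent for $|\lambda|<\lambda_*$, where $\lambda_*>0$ depends only on $f$ and on the data. For these $\xi$, the second fundamental form of $F$ is uniformly injective on $S^2(\ker\xi)$. Outside $S$ we have $F=\tf$.

Let $\Gamma$ consist of the non-zero multiples of these $\xi$ over $U$, together with the non-characteristic covectors of $f$ over $M\setminus S$. By Lemma~\ref{phases} there is a system of phases with $\Xi_{256q}\subset\Gamma$. We denote its metric by $\gamma'$. For every family $\tf$ satisfying \eqref{tfbounds}, the maps $F_\ep$ are $\ep^{-2}$-controlled on this set $\Xi_{256q}$ when $\ep$ is small.

Next we choose $\tf$ so as to solve the constraint. Put
\[N=4K,\qquad D=4N,\qquad A=4l+20,\qquad\delta=\ep^{1/2},\qquad\mu=\delta^{-1/A}.\]
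Take a second system of phases, with metric $G(f)$, such that $\Xi_H$ is non-characteristic for $f$, where $H=qD^{4N}$. The map $f^\delta=(1-\delta)^{1/2}f$ satisfies \eqref{hyp} for this system with a constant $\Lambda$. Let $\cE(v)$ be the Taylor polynomial of degree $D$, in the $l$-jet of $v$, of
\[\sum_{j=1}^{2K}\ep^je^{(j)}[f^\delta+v].\]
Its coefficients are slow and $\cO(\delta^2)$. Proposition~\ref{stage}, applied to $f^\delta$ and $h=-\ep^K\gamma'$, gives a field $v=\cO(\delta^{1/2})$. Put $\tf=f^\delta+v$. Then
\[\|\tf-f\|_{l+3+s}\le C_s\delta^{1/4}\mu^s,\]
which implies \eqref{tfbounds}. As $\|v\|_l\le C\delta^{1/4}$, the Taylor remainder is $O(\delta^N)=O(\ep^{2K})$. Since $G(f^\delta)+\delta G(f)=G(f)$, equation \eqref{GF} becomes
\[G(F)=G(f)+\varrho^2dt^2-\ep^K\gamma'+O(\ep^{2K}).\]
Theorem~\ref{exact}, for the first system of phases, now gives admissible immersions $f_\ep$ with the required metric and with $\|f_\ep-F_\ep\|_3\le\ep$.

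We have $f_\ep\to f$ and $df_\ep=df+dt\otimes w_0+o(1)$, where $w_0$ is bounded and normal to $f$. If $\varpi$ is the nearest point projection from a tubular neighbourhood of $f(M)$ to $M$, then $\varpi\circ f_\ep$ tends to the identity in $C^1$. Hence $f_\ep$ is an embedding for small $\ep$. For type II we have $u^{(0)}=0$ and $\ddot u^{(1)}[f]=\dot w_1$, and differentiating $F_\ep$ gives \eqref{jets}.
\end{proof}

\section{Embeddings satisfying the non-characteristic condition}\label{sec-ex}

It remains to find embeddings to which Theorems~\ref{stable} and~\ref{twist} apply. For the local problem one flat example is enough.

\begin{Example}\label{flat}
Let $\varphi:\R^n\to\R^k$ be an isometric immersion of the Euclidean metric with $\varphi(0)=0$, and let $X\in\R^n$ be a unit vector. Let $z$ be the orthogonal coordinate on $\R^k$ in the direction $d\varphi_0(X)$. Replacing $z$ by $(\sin z,1-\cos z)$ gives an isometric immersion $\R^n\to\R^{k+1}$. Its second fundamental form at $0$ is that of $\varphi$, with the additional component $\langle X,\cdot\rangle^2$.

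Start with the identity of $\R^n$, and repeat this for $s_{n-1}$ unit vectors $X\in\R^{n-1}$ whose squares form a basis of $S^2\R^{n-1}$. The result is an isometric immersion $\R^n\to\R^{s_n}\subset\R^{s_n+1}$ for which $dx^n$ is non-characteristic at $0$. Its restriction to a small closed ball about $0$ is an admissible embedding.
\end{Example}

\begin{proof}[Proof of Theorem~\ref{local}]
The case $n=1$ is trivial. For $n\ge2$ choose coordinates centred at the given point with $g_{ij}(0)=\delta_{ij}$. On the ball of Example~\ref{flat}, the metrics $g_{ij}(\rho x)\,dx^idx^j$ converge in $C^\infty$ to the Euclidean metric as $\rho\to0$. By Theorem~\ref{stable}, for small $\rho$ such a metric is induced by a smooth map $f$ into $\R^{s_n+1}$. This map is $C^3$-close to an embedding and hence is an embedding. Then $x\mapsto\rho f(x/\rho)$ embeds a neighbourhood of the point isometrically.
\end{proof}

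For the global problem we need to make a given one-form non-characteristic without changing the induced metric. This is the purpose of the data of type II.

\begin{Lemma}\label{transv}
Let $M$ be closed, let $m\ge n+1$, and let $\xi$ be a one-form without zeros on a compact set $Y\subset M$. Then every admissible embedding $f$ is a $C^2$-limit of admissible embeddings that induce $G(f)$ and for which $\xi$ is non-characteristic on $Y$.
\end{Lemma}
\begin{proof}
By the rank of a $2$-jet we mean the rank of its second fundamental form on $S^2(\ker\xi)$. It is lower semicontinuous. Let $r$ be the smallest rank of $j^2f$ on $Y$, and suppose that $r<s_{n-1}$. It suffices to raise $r$ by an arbitrarily $C^2$-small change that preserves the induced metric.

Let $x\in Y$ be a point of rank $r$. Choose local sections $\sigma_0,\dots,\sigma_r$ of $S^2(\ker\xi)$ such that, at $x$, the vectors $\II(\sigma_1),\dots,\II(\sigma_r)$ are independent, $\sigma_0\ne0$ and $\II(\sigma_0)=0$. For jets near $j^2f(x)$ let $\Psi_0$ be the component of $\II(\sigma_0)$ orthogonal to $\II(\sigma_1),\dots,\II(\sigma_r)$. This is a smooth function that vanishes on the jets of rank at most $r$.

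If covectors $\eta$ tend to $\xi_x$, then unit vectors in $\cN(\eta)$ can accumulate only in $\cN(\xi_x)$. So the orthogonal projection $\mathrm{pr}:\cN(\eta)\to\cN(\xi_x)$ is injective for $\eta$ near $\xi_x$. By Lemma~\ref{symbol} we can choose such an $\eta$ to be non-characteristic and to satisfy $\sigma_0(\eta,\eta)\ne0$. At $j^2f(x)$ we have
\[d\Psi_0(\eta^2\otimes w)=\sigma_0(\eta,\eta)\,\mathrm{pr}(w)\qquad\text{for }w\in\cN(\eta).\]
Choose coordinates with $dt_x=\eta$, and compose $\Psi_0$ with a suitable linear map to $\R^m$. We obtain a smooth map $\Psi:\cV\to\R^m$ on an open neighbourhood $\cV$ of $j^2f(x)$ such that:
\begin{enumerate}[(a)]
\item $\Psi$ vanishes on the jets of rank at most $r$;
\item for every jet in $\cV$, the covector $dt$ is non-characteristic and the map $w\mapsto d\Psi(dt^2\otimes w)$ is an isomorphism $\cN(dt)\to\R^m$.
\end{enumerate}
Choose a coordinate ball $U$ about $x$ with $j^2f(\overline U)\subset\cV$.

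Cover the compact set of points of rank $r$ in $Y$ by the interiors of finitely many compact sets $Y_i\subset U_i$, where $(U_i,\cV_i,\Psi_i)$ are as above. We treat the $Y_i$ one after the other. Let $f'$ be the current embedding. It is so close to $f$ that $j^2f'(\overline U_i)\subset\cV_i$. Apply Theorem~\ref{twist} to $f'$ and data of type II on $U_i$, with $\chi=1$ near $Y_i$ and with $\cP$ a cube about $0\in\R^{2m}$. Near $Y_i$,
\[\dot w_1=\sum_{\kappa=1}^m(p_\kappa\cos\theta+p_{m+\kappa}\sin\theta)\,\nu_\kappa .\]
Choose first $\cP$ and then $\ep$ small. By \eqref{jets}, the resulting embeddings $f'_{\ep,p}$ are as $C^2$-close to $f'$ as we wish. By \eqref{jets} and (b), the map
\[(x,p)\longmapsto\Psi_i\big(j^2f'_{\ep,p}(x)\big)\]
has surjective derivative in $p$ for $x$ near $Y_i$. Its zero set is therefore a submanifold of dimension $n+m<2m$, whose projection to $\cP$ has measure zero. For $p$ outside this projection, $f'_{\ep,p}$ has rank greater than $r$ on $Y_i$, by (a).

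If each change is small enough, the rank stays greater than $r$ on the sets already treated and on the part of $Y$ outside the interiors of the $Y_i$. This proves the Lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
The case $n=1$ is elementary, so let $n\ge2$. A metric on a compact manifold with boundary extends smoothly to the double, so we may assume that $M$ is closed. We have $m\ge n+1$. Let $f_0:M\to\R^q$ be strictly short; a constant map is an example.

Cover $M$ by finitely many closed coordinate balls. Over each of them, the $2$-jets for which the vectors \eqref{basis} are dependent form a finite union of submanifolds of codimension at least $q-s_n+1>n$. Moreover $q\ge2n+1$. By Thom's transversality theorem and Whitney's embedding theorem, an arbitrarily small perturbation makes $f_0$ an admissible embedding, which is still strictly short.

The construction in Lemma~\ref{phases}, with small neighbourhoods, gives a finite decomposition
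\[g-G(f_0)=\sum_{j=1}^I\varrho_j^2\,dt_j^2,\]
where $t_j$ is a coordinate on a closed coordinate ball $\overline U_j$ and $\varrho_j\in C_c^\infty(U_j)$. Suppose that $f_{j-1}$ is an admissible embedding inducing $G(f_0)+\sum_{i<j}\varrho_i^2dt_i^2$. By Lemma~\ref{transv} we may assume that $dt_j$ is non-characteristic for $f_{j-1}$ on $\overline U_j$. Theorem~\ref{twist}, with data of type I, then gives an admissible embedding $f_j$ with
\[G(f_j)=G(f_{j-1})+\varrho_j^2dt_j^2 .\]
The last embedding $f_I$ induces $g$. Each of the finitely many changes can be made arbitrarily small in $C^0$, which proves the approximation statement.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLL}
H.~Baum, T.~Leistner, and A.~Lischewski.
\newblock Cauchy problems for Lorentzian manifolds with special holonomy.
\newblock {\em Differential Geom. Appl.}, 45:43--66, 2016.

\bibitem{BGY}
R.~L. Bryant, P.~A. Griffiths, and D.~Yang.
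\newblock Characteristics and existence of isometric embeddings.
\newblock {\em Duke Math. J.}, 50:893--994, 1983.

\bibitem{Burstin}
C.~Burstin.
\newblock Ein Beitrag zum Problem der Einbettung der Riemannschen R\"aume in euklidischen R\"aumen.
\newblock {\em Mat. Sb.}, 38:74--85, 1931.

\bibitem{CHI}
W.~Cao, J.~Hirsch, and D.~Inauen.
\newblock A Nash-Kuiper theorem for isometric immersions beyond Borisov's exponent.
\newblock Preprint, 2025.

\bibitem{CHIL}
W.~Cao, J.~Hirsch, D.~Inauen, and M.~Lewicka.
\newblock Full flexibility of the Monge-Amp\`ere system in codimension $d_*-d+1$.
\newblock Preprint.

\bibitem{Cartan}
\'E.~Cartan.
\newblock Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien.
\newblock {\em Ann. Soc. Polon. Math.}, 6:1--7, 1927.

\bibitem{CDS}
S.~Conti, C.~De~Lellis, and L.~Sz\'ekelyhidi, Jr.
\newblock $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings.
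\newblock In {\em Nonlinear partial differential equations}, volume~7 of {\em Abel Symp.}, pages 83--116. Springer, 2012.

\bibitem{Greene}
R.~E. Greene.
\newblock Isometric embeddings of Riemannian and pseudo-Riemannian manifolds.
\newblock {\em Mem. Amer. Math. Soc.}, 97, 1970.

\bibitem{Gromov86}
M.~Gromov.
\newblock {\em Partial differential relations}.
\newblock Springer, Berlin, 1986.

\bibitem{Gromov17}
M.~Gromov.
\newblock Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems.
\newblock {\em Bull. Amer. Math. Soc.}, 54:173--245, 2017.

\bibitem{GR}
M.~Gromov and V.~A. Rokhlin.
\newblock Embeddings and immersions in Riemannian geometry.
\newblock {\em Russian Math. Surveys}, 25(5):1--57, 1970.

\bibitem{Guenther}
M.~G\"unther.
\newblock Isometric embeddings of Riemannian manifolds.
\newblock In {\em Proceedings of the International Congress of Mathematicians (Kyoto, 1990)}, pages 1137--1143. Math. Soc. Japan, 1991.

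\bibitem{HanHong}
Q.~Han and J.-X. Hong.
\newblock {\em Isometric embedding of Riemannian manifolds in Euclidean spaces}, volume 130 of {\em Mathematical Surveys and Monographs}.
\newblock Amer. Math. Soc., 2006.

\bibitem{IL}
D.~Inauen and M.~Lewicka.
\newblock Full flexibility of isometric immersions of metrics with low H\"older regularity in Poznyak theorem's dimension.
\newblock Preprint.

\bibitem{Janet}
M.~Janet.
\newblock Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien.
\newblock {\em Ann. Soc. Polon. Math.}, 5:38--43, 1926.

\bibitem{Kallen}
A.~K\"all\'en.
\newblock Isometric embedding of a smooth compact manifold with a metric of low regularity.
\newblock {\em Ark. Mat.}, 16:29--50, 1978.

\bibitem{Nash54}
J.~Nash.
\newblock $C^1$ isometric imbeddings.
\newblock {\em Ann. of Math. (2)}, 60:383--396, 1954.

\bibitem{Nash56}
J.~Nash.
\newblock The imbedding problem for Riemannian manifolds.
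\newblock {\em Ann. of Math. (2)}, 63:20--63, 1956.

\bibitem{Poznyak}
\`E.~G. Poznyak.
\newblock Isometric immersions of two-dimensional Riemannian metrics in Euclidean space.
\newblock {\em Russian Math. Surveys}, 28(4):47--77, 1973.

\end{thebibliography}
\end{document}
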